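\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{tm}{Theorem}[subsection]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem*{app}{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[tm]{Definition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{ex}[tm]{Example}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\dlog}{\operatorname{dlog}}
\newcommand{\Kos}{\operatorname{Kos}}

\title{Splitting the logarithmic de Rham complex\\ of complete intersections\\ in quasi-$F$-split varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By a theorem of Deligne and Illusie, the de Rham complex of a smooth variety in characteristic $p$ splits into its cohomology sheaves if the variety lifts modulo $p^2$ and has dimension at most $p$. Petrov has shown that the dimension bound is necessary in general, and unnecessary for quasi-$F$-split varieties. We prove that the splitting holds, in every dimension and for every $p$, for all smooth complete intersections in a quasi-$F$-split variety. Logarithmic poles are allowed along any simple normal crossings divisor cut out by divisors of the ambient variety. No positivity and no compatibility with the Frobenius splitting are required. We deduce Hodge-to-de Rham degeneration and the vanishing theorems of Akizuki--Nakano and Kawamata--Viehweg for ample $\mathbb Q$-divisors on these pairs.
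\end{abstract}

\tableofcontents

\section{Introduction and main theorem}

Let $k$ be a perfect field of characteristic $p>0$, let $X$ be a smooth $k$-variety of dimension $d$ and let $D$ be a simple normal crossings divisor on $X$, possibly zero. Set $\cO:=\cO_X$ and $\Omega^a:=\Omega^a_{X/k}(\log D)$. The de Rham complex $K:=\Omega^\bullet$ is linear over the sheaf $\cO'\subseteq\cO$ of $p$-th powers. For an $\cO$-module $M$, let $M'$ be the $\cO'$-module obtained through the isomorphism $\cO\to\cO'$, $x\mapsto x^p$. The Cartier isomorphism reads $\cH^a(K)\cong(\Omega^a)'$. Background can be found in \cite{DI,Il}.

One says that $K$ is \emph{decomposable} if there is an isomorphism
\begin{equation}\label{dec}
K\;\cong\;\bigoplus_{a=0}^d(\Omega^a)'[-a]\qquad\text{in the derived category }D(\cO').
\end{equation}
This is the substitute for the Hodge decomposition in characteristic $p$. For which pairs $(X,D)$ does it hold?

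Suppose first that $D=0$. Deligne and Illusie \cite{DI} proved that a lifting of $X$ to $W_2(k)$ is necessary, and that it is sufficient if $d\le p$. They asked about larger $d$, and Illusie \cite[7.11]{Il} raised the question for specific classes of varieties. By work of Drinfeld, Bhatt--Lurie and Li--Mondal, a lifting splits any truncation of $K$ in $p$ consecutive degrees; see the account of Achinger and Suh \cite{AS}, who also prove degeneration and vanishing for $F$-split varieties of dimension $p+1$. Petrov \cite{P1} found liftable varieties of dimension $p+1$ for which (\ref{dec}) fails. He then proved (\ref{dec}) for all smooth quasi-$F$-split varieties \cite{P2}, which settles the cases of quadrics and of flag varieties. A projective variety of positive dimension with ample canonical bundle is never quasi-$F$-split.

In this paper we show that it is enough for $X$ and $D$ to be \emph{cut out by divisors in} a quasi-$F$-split variety $P$ (Theorem \ref{main}). This covers smooth hypersurfaces and complete intersections of all degrees in projective spaces, toric varieties, flag varieties, ordinary abelian varieties and Calabi--Yau varieties of finite height. For $X=P$, it gives logarithmic vanishing theorems with an arbitrary simple normal crossings boundary, in every dimension.

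The main technical statement is Proposition \ref{mech}. If $\cA$ is the structure sheaf of a divided power thickening of $(X,D)$ in characteristic $p$, then $\cA$ is an $\cO'$-algebra and $\cA\otimes_{\cO'}K$ is decomposable. Hence $K$ is decomposable as soon as $\cO'$ is a direct summand of $\cA$. When $X$ has equations $f_1,\dots,f_r$ in $P$, we use
\begin{equation}\label{witt}
\cA\;=\;W_m\cO_P\big/\big(p,[f_1]^p,\dots,[f_r]^p\big).
\end{equation}
A quasi-$F$-splitting of $P$ seldom induces one of $X$, but it always induces a retraction $\cA\to\cO'$.

The strategy of decomposing $K$ after a base change and then taking a retract, and the use of $W_m\cO/p$ for this purpose, are taken from \cite{P2}, whose theorem is the case $X=P$, $D=0$ of ours. The double complex formed by a connection and its $p$-curvature goes back to Ogus \cite{Og} and Ogus--Vologodsky \cite{OV}, and the envelope in \S\ref{env} is a special case of Kato's logarithmic one \cite{Kato}. Teichm\"uller representatives are familiar from the canonical liftings of $F$-split varieties; see \cite{Zd}. What we add is the thickening (\ref{witt}), with its divided powers and its boundary divisors. We prove the required form of the base change statement directly.

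Ishizuka and Yoshikawa \cite{IY} have recently studied Hodge--Tate splitting and Akizuki--Nakano vanishing. I have not been able to compare their results with these in detail. Special cases, such as $P$ toric and $D=0$, may overlap, and no priority is claimed for them.

Remark \ref{lci} and Example \ref{plane} show that neither the hypothesis on $X$ nor the one on $D$ can be dropped. The appendix, which is independent of the rest, uses a Lefschetz operator to extend the Deligne--Illusie range to $d<2p$ for symplectic varieties.

\subsection{The main theorem}

Following Yobuko \cite{Yo}, a $k$-variety $P$ is \emph{quasi-$F$-split} if, for some $m\ge1$, the restriction $W_m\cO_P\to\cO_P$ factors $W_m\cO_P$-linearly through the Frobenius $W_m\cO_P\to F_*W_m\cO_P$. In particular, there is a map of sheaves of abelian groups
\begin{equation}\label{phi}
\varphi:W_m\cO_P\longrightarrow\cO_P,\qquad \varphi(1)=1,\qquad \varphi([a]^py)=a\,\varphi(y),
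\end{equation}
where $[a]$ is the Teichm\"uller representative of $a\in\cO_P$. The case $m=1$ is that of $F$-split varieties.

\begin{tm}\label{main}
Let $P$ be a quasi-$F$-split $k$-variety and let $Z_1,\dots,Z_r$, $G_1,\dots,G_s$ be effective Cartier divisors on $P$, with $r,s\ge0$. Assume that:
\begin{itemize}
\item the scheme $X:=Z_1\cap\dots\cap Z_r$ is smooth of pure dimension $d$, and local equations of the $Z_i$ form a regular sequence at each of its points;
\item the $D_j:=G_j\cap X$ are smooth divisors on $X$, and $D:=\sum D_j$ has simple normal crossings.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item The complex $K=\Omega^\bullet_X(\log D)$ is decomposable.
\item If $X$ is proper, the spectral sequence $H^b(X,\Omega_X^a(\log D))\Rightarrow H^{a+b}(X,K)$ degenerates at $E_1$.
\item If $X$ is projective and $A$ is an ample $\mathbb Q$-divisor on $X$ whose fractional part is supported in $D$, then
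\[
H^b\big(X,\Omega^a_X(\log D)(-\lceil A\rceil)\big)=0\qquad\text{for }a+b<d.
\]
In particular, $H^b(X,\omega_X(\lceil A\rceil))=0$ for $b>0$.
\end{enumerate}
\end{tm}

The variety $P$ need not be proper or smooth, and $A$ need not extend to $P$.

\begin{proof}
At a point of $X$, the local ring of $P$ is regular, since its quotient by a regular sequence is. We may therefore replace $P$ by its smooth locus, which inherits (\ref{phi}).

Proposition \ref{thick} shows that (\ref{witt}) is a split thickening of $(X,D)$, in the sense of Definition \ref{def}. Proposition \ref{mech} then yields (1). Parts (2) and (3) are deduced from (1) in \S\ref{van}.
\end{proof}

\section{The splitting}

\subsection{The de Rham complex and divided powers}\label{prel}

Throughout, $X$ is smooth of pure dimension $d$ and $D=\sum D_j$ is a simple normal crossings divisor with the $D_j$ smooth.

By \emph{logarithmic coordinates} on an affine open $U\subseteq X$ we mean an \'etale map $(t_1,\dots,t_d):U\to\mathbb A^d$ such that each $D_j$ meeting $U$ is defined by one of the $t_i$, and the remaining $t_i$ are units. They exist near every closed point: complete the equations of the $D_j$ through the point to a regular system of parameters, and add $1$ to each new parameter.

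In such coordinates the $\dlog t_i$ form a basis of $\Omega^1$, and the monomials $t^\nu$ with $\nu\in[0,p-1]^d$ form a basis of $\cO$ over $\cO'$. For a sheaf $M$ of $\mathbb F_p$-vector spaces and $\nu\in\mathbb Z^d$, set
\[
\Kos(\nu;M):=\Big(M\otimes_{\mathbb F_p}\Lambda^\bullet(\dlog t_1,\dots,\dlog t_d),\ \ \sum\nu_i\dlog t_i\wedge\Big).
\]
This complex is acyclic unless $\nu\equiv0$ modulo $p$. We have
\begin{equation}\label{loc}
K|_U=\bigoplus_{\nu\in[0,p-1]^d}t^\nu\,\Kos(\nu;\cO').
\end{equation}

We call any bounded complex decomposable if it is isomorphic, in the derived category, to the sum of its shifted cohomology sheaves. The isomorphism can then be chosen to induce the identity on cohomology.

\begin{lm}\label{ret}
A retract of a bounded decomposable complex is decomposable.
\end{lm}

\begin{proof}
Let $M\to N\to M$ be the identity, with $N$ decomposable. The composite $\cH^a(M)[-a]\to\cH^a(N)[-a]\to N\to M$ induces the identity on $\cH^a$. The sum of these composites over $a$ is an isomorphism.
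\end{proof}

Let $R$ be an $\mathbb F_p$-algebra and let $J\subseteq R$ be an ideal with divided powers (PD) $\gamma_n$. We use the following standard facts; see \cite[\S3]{BO} and \cite{St}.
\begin{itemize}
\item[(a)] For $x\in J$ we have $x^p=0$, and $\gamma_n(x)=x^n/n!$ if $n<p$. The $\gamma_n$ are determined by their values on generators of $J$.
\item[(b)] If $R\to S$ is flat, the $\gamma_n$ extend to $JS$.
\item[(c)] If $M$ is an $R$-module, the ideal $J\oplus M$ of the square-zero extension $R\oplus M$ has the divided powers $\gamma_n(x+y)=\gamma_n(x)+\gamma_{n-1}(x)y$, where $x\in J$, $y\in M$, $n\ge1$.
\item[(d)] The PD polynomial algebra $R\langle\eta_1,\dots,\eta_d\rangle$ is free over $R$ on the monomials $\prod\eta_i^{[n_i]}$. The ideal generated by $J$ and the $\eta_i^{[n]}$, $n>0$, has divided powers. A PD homomorphism over $(R,J)$ from this algebra to a PD ring $(S,J_S)$ amounts to a choice of the images of the $\eta_i$ in $J_S$. The $R$-linear operators $\partial_i$ with $\partial_i\eta_i^{[n]}=\eta_i^{[n-1]}$ are commuting PD derivations, that is, derivations with $\partial_i\gamma_n(x)=\gamma_{n-1}(x)\partial_ix$.
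\end{itemize}

\subsection{Thickenings and their envelopes}\label{env}

\begin{defi}\label{def}
A \emph{thickening} of $(X,D)$ consists of:
\begin{itemize}
\item a closed immersion of $k$-schemes $X\subseteq T$, together with divided powers on its ideal $\cJ\subseteq\cA:=\cO_T$;
\item for each $j$, an ideal $\cI_j\subseteq\cA$, locally generated by a non-zero-divisor, whose image in $\cO$ is the ideal of $D_j$.
\end{itemize}
By (a), $T$ and $X$ have the same underlying space, and there is a ring homomorphism
\[
\pi:\cO'\longrightarrow\cA,\qquad x^p\longmapsto\tilde x^{\,p},
\]
where $\tilde x$ is any local lift of $x$. The thickening is \emph{split} if there is an $\cO'$-linear map $\rho:\cA\to\cO'$ with $\rho(1)=1$.
\end{defi}

Fix a thickening. A \emph{chart} is a system of logarithmic coordinates $t_i$ together with lifts $\tau_i\in\cA$, such that $\tau_i$ generates $\cI_j$ whenever $t_i$ defines $D_j$. Charts cover $X$: choose the generators of the $\cI_j$ first.

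A \emph{test algebra} over an open subset of $X$ is a quasi-coherent $\cA$-algebra $\cB$ with the following data: an $\cA$-algebra map $\cB\to\cO$; divided powers on its kernel $\cJ_\cB$, compatible with those on $\cJ$; and a $k$-algebra section $\alpha:\cO\to\cB$. We require that each local generator $\tau$ of each $\cI_j$ be a non-zero-divisor in $\cB$, and that its image $t\in\cO$ satisfy
\begin{equation}\label{test}
\alpha(t)\in\tau\,(1+\cJ_\cB).
\end{equation}
Condition (\ref{test}) holds automatically for every unit $\tau$ of $\cA$. It therefore suffices to check it for one generator of $\cI_j$. Morphisms of test algebras are PD homomorphisms of $\cA$-algebras respecting the maps to and from $\cO$.

\begin{lm}\label{envl}
There is a test algebra $\cE$ over $X$ which in every chart has the form
\[
\cE=\cA\langle\eta_1,\dots,\eta_d\rangle,\qquad\alpha(t_i)=\tau_iu_i,\qquad u_i:=1+\eta_i.
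\]
The maps $\alpha$ and $\pi$ agree on $\cO'$.
\end{lm}

\begin{proof}
In a chart, define $\cE$ by the displayed formula, with the divided powers of (d). The kernel of $\cE\to\cO$ is a nil ideal and $\cO$ is \'etale over $k[t_1,\dots,t_d]$. Hence there is a unique section $\alpha$ with $\alpha(t_i)=\tau_iu_i$. Since $\cE$ is free over $\cA$, the $\tau_i$ are non-zero-divisors in it. So $\cE$ is a test algebra.

Let $\cB$ be a test algebra over an open subset of the chart. There are unique $b_i\in\cJ_\cB$ with $\alpha(t_i)=\tau_i(1+b_i)$, and any morphism $\cE\to\cB$ must send $\eta_i$ to $b_i$. By (d), exactly one PD homomorphism does so. It respects the sections $\alpha$, by uniqueness of \'etale liftings. Thus $\cE$ is initial over every open subset of the chart, and the algebras of different charts glue canonically.

Finally, $\alpha(x)-\tilde x$ lies in $\cJ_\cE$, so $\alpha(x)^p=\tilde x^{\,p}$ by (a).
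\end{proof}

We view $\cE$ as an $\cO$-module through $\alpha$. In a chart, set $\theta_i:=u_i\partial_i$, and let $e_i\in(\Omega^1)'$ be the basis corresponding to the $\dlog t_i$.

\begin{lm}\label{ops}
The operators
\[
\nabla:=\sum\theta_i\otimes\dlog t_i:\ \cE\to\cE\otimes_\cO\Omega^1,\qquad
\psi:=\sum\partial_i^{\,p}\otimes e_i:\ \cE\to\cE\otimes_{\cO'}(\Omega^1)'
\]
do not depend on the chart. The first is an integrable logarithmic connection, and the second is $\cO$-linear.
\end{lm}

\begin{proof}
The operator $\nabla$ is an $\cA$-linear PD derivation. It satisfies $\nabla\alpha(x)=1\otimes dx$, since both sides are derivations in $x$ that agree on the $t_i$. These properties characterize it: they force $\tau_i\nabla\eta_i=\tau_iu_i\dlog t_i$, and $\tau_i$ is a non-zero-divisor. So $\nabla$ is a globally defined logarithmic connection. It is integrable because the $\theta_i$ commute.

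The $\alpha(t_i)$ are non-zero-divisors in $\cE$, so the assertions about $\psi$ can be checked on $X\setminus D$. There, by \cite[\S5]{Katz}, the $p$-curvature $v\mapsto\nabla_v^p-\nabla_{v^p}$ is an additive, $p$-linear map from vector fields to $\cO$-linear endomorphisms of $\cE$. It thus defines an $\cO$-linear map $\cE\to\cE\otimes_{\cO'}(\Omega^1)'$ independent of coordinates.

This map is $\psi$. Indeed, the fields $v_i=t_i\,\partial/\partial t_i$ satisfy $v_i^p=v_i$ and $\nabla_{v_i}=\theta_i$. Since $[\partial_i,u_i]=1$ and $u_i^p=1$, we get
\[
\theta_i^p-\theta_i=\theta_i(\theta_i-1)\cdots(\theta_i-p+1)=u_i^p\partial_i^{\,p}=\partial_i^{\,p}.\qedhere
\]
\end{proof}

\subsection{A splitting mechanism for thickenings}

\begin{pr}\label{mech}
For every thickening of $(X,D)$, there is an isomorphism in $D(\cO')$:
\[
\cA\otimes_{\cO'}K\;\cong\;\bigoplus_b\cA\otimes_{\cO'}(\Omega^b)'[-b].
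\]
If the thickening is split, then $K$ is decomposable.
\end{pr}

\begin{proof}
Form the double complex
\[
C^{a,b}:=\cE\otimes_\cO\Omega^a\otimes_{\cO'}(\Omega^b)',\qquad0\le a,b\le d,
\]
whose first differential is the de Rham differential of $\nabla$ and whose second is the exterior product with $\psi$. Both are globally defined and $\cO'$-linear by Lemma \ref{ops}. In a chart, $C$ is the Koszul complex of the $2d$ operators $\theta_i$ and $\partial_i^{\,p}=\theta_i^p-\theta_i$ on $\cE$. These commute, so $C$ is indeed a double complex.

Since $\alpha=\pi$ on $\cO'$, the inclusion $\cA\subseteq\cE$ gives maps $\cA\otimes_{\cO'}\Omega^a\to C^{a,0}$ and $\cA\otimes_{\cO'}(\Omega^b)'\to C^{0,b}$. As $\nabla$ and $\psi$ vanish on $\cA$, they define maps of complexes
\begin{equation}\label{roof}
\cA\otimes_{\cO'}K\ \xrightarrow{\ \lambda\ }\ \operatorname{Tot}C\ \xleftarrow{\ \mu\ }\ \bigoplus_b\cA\otimes_{\cO'}(\Omega^b)'[-b],
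\end{equation}
where the right-hand side has zero differential. We check in a chart that both are quasi-isomorphisms. There
\[
\cE=\cA\otimes_{\mathbb F_p}\mathbb F_p\langle\eta_1\rangle\otimes\dots\otimes\mathbb F_p\langle\eta_d\rangle,
\]
and $\theta_i$, $\partial_i^{\,p}$ act on the factor $\mathbb F_p\langle\eta_i\rangle$ only. We may therefore use the K\"unneth formula over $\mathbb F_p$.

\medskip\noindent\emph{The map $\mu$.}
On $\mathbb F_p\langle\eta_i\rangle$, the operator $\partial_i$ is surjective with kernel $\mathbb F_p$. The same holds for $\theta_i$, since $u_i$ is a unit. So $C^{\bullet,b}$ is a resolution of $\cA\otimes_{\cO'}(\Omega^b)'$ for each $b$, and $\mu$ is a quasi-isomorphism.

\medskip\noindent\emph{The map $\lambda$.}
On $\mathbb F_p\langle\eta_i\rangle$, the operator $\partial_i^{\,p}$ is surjective. Its kernel is spanned by the $\eta_i^{[n]}$ with $n<p$, and has the basis $1,u_i,\dots,u_i^{p-1}$. Hence $\operatorname{Tot}C$ is quasi-isomorphic to its subcomplex $\ker(\psi)\otimes_\cO\Omega^\bullet\subseteq C^{\bullet,0}$. Since $\theta_iu^\nu=\nu_iu^\nu$, this subcomplex is
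\[
\bigoplus_{\nu\in[0,p-1]^d}u^\nu\Kos(\nu;\cA).
\]
By (\ref{loc}), the source of $\lambda$ is $\bigoplus_\nu t^\nu\Kos(\nu;\cA)$, with the same index set. We have $\alpha(t^\nu)=\tau^\nu u^\nu$, so $\lambda$ is multiplication by $\tau^\nu$ on the summand of index $\nu$. For $\nu=0$ it is the identity. For $\nu\ne0$ both summands are acyclic. So $\lambda$ is a quasi-isomorphism.

\medskip
This proves the first assertion. If $\rho$ is a splitting, the maps of complexes
\[
K\xrightarrow{\ \pi\otimes1\ }\cA\otimes_{\cO'}K\xrightarrow{\ \rho\otimes1\ }K
\]
compose to the identity, and Lemma \ref{ret} applies.
\end{proof}

\subsection{The Witt thickening of a complete intersection}

We return to the setting of Theorem \ref{main}, with $P$ smooth and $\varphi$ as in (\ref{phi}). Let $f_i$ and $g_j$ be local equations of $Z_i$ and $G_j$. They are unique up to units, and Teichm\"uller representatives are multiplicative. Hence the sheaf $\cA$ of (\ref{witt}) and the ideals $\cI_j:=([g_j])\subseteq\cA$ are globally defined.

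The sheaf $\cA$ is the structure sheaf of a closed subscheme of $(P,W_m\cO_P)$. It is an algebra over $W_m(k)/p=k$, and it surjects onto $\cO=\cO_X$. Let $\cJ$ be the kernel.

\begin{pr}\label{thick}
The ideal $\cJ$ has divided powers that make $(\cA,\cI_j)$ a split thickening of $(X,D)$.
\end{pr}

\begin{proof}
Set $Q:=W_m\cO_P/p$ and $I:=\ker(Q\to\cO_P)$. The ideal $I$ is the image of the Verschiebung $V$. The identity $V(x)V(y)=pV(xy)$ gives $I^2=0$, so $I$ is an $\cO_P$-module.

\medskip\noindent\emph{Step 1: $I$ is locally free.}
We have $p\,(a_0,a_1,\dots)=(0,a_0^p,a_1^p,\dots)$ and $[a]V^n(x)=V^n([a]^{p^n}x)$. Filter $I$ by the images of the $V^n$. As $P$ is reduced, for $1\le n<m$ the $n$-th graded piece is $\cO_P/\cO_P^p$, on which $a\in\cO_P$ acts as multiplication by $a^{p^n}$. This is the module $F_*^{n-1}(F_*\cO_P/\cO_P)$. It is locally free because $P$ is smooth.

\medskip\noindent\emph{Step 2: local structure.}
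Near a closed point of $X$, the $f_i$ and those $g_j$ that vanish at the point are part of a system of \'etale coordinates $z_l$ on $P$. Shrink $P$ so that the other $g_j$ are units. Since $I^2=0$, there is a $k$-algebra section $\cO_P\to Q$ with $z_l\mapsto[z_l]$. It identifies $Q$ with the square-zero extension $\cO_P\oplus I$. Consequently
\begin{equation}\label{str}
\cA=R\oplus(I\otimes R),\qquad\cJ=(f_1,\dots,f_r)R\oplus(I\otimes R),
\end{equation}
where $R:=\cO_P/(f_1^p,\dots,f_r^p)$. The elements $[f_i]$, and the $[g_j]$ for the $g_j$ among the coordinates, correspond to $f_i,g_j\in R$.

Each $g_j$ is a non-zero-divisor in $R$. By Step 1, $\cA$ is locally free over $R$. So each $[g_j]$ is a non-zero-divisor in $\cA$, and the $\cI_j$ are as required.

\medskip\noindent\emph{Step 3: divided powers.}
We claim that $\cJ$ has a unique PD structure such that
\begin{equation}\label{norm}
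\gamma_n([f_i])=0\quad(n\ge p),\qquad\gamma_n(y)=0\quad(y\in I\cA,\ n\ge2).
\end{equation}
Uniqueness on every open set follows from (a), since $\cJ$ is generated by $I$ and the $[f_i]$. The conditions (\ref{norm}) do not depend on the equations chosen, because $\gamma_n([vf_i])=[v]^n\gamma_n([f_i])$. It is therefore enough to prove existence locally.

In $k\langle x_1,\dots,x_r\rangle$, the ideal generated by the $x_i^{[n]}$ with $n\ge p$ is stable under divided powers, since $\gamma_l(x_i^{[n]})$ is a multiple of $x_i^{[ln]}$. The quotient is $R_0:=k[x_1,\dots,x_r]/(x_1^p,\dots,x_r^p)$. So the ideal $(x_1,\dots,x_r)$ of $R_0$ has divided powers with $\gamma_n(x_i)=0$ for $n\ge p$.

The map $R_0\to R$, $x_i\mapsto f_i$, is flat, as the $f_i$ are part of a system of \'etale coordinates. By (b), the divided powers extend to $(f_1,\dots,f_r)R$. By (c) and (\ref{str}), they extend to $\cJ$, and the extension satisfies (\ref{norm}).

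\medskip\noindent\emph{Step 4: the splitting.}
By (\ref{phi}), we have $\varphi(py)=0$ and $\varphi([f_i]^py)=f_i\varphi(y)$. So $\varphi$ induces an additive map $\bar\varphi:\cA\to\cO_X$. Set $\rho(y):=\bar\varphi(y)^p\in\cO'$. Then $\rho$ is additive and $\rho(1)=1$. If $a\in\cO_P$ lifts $x\in\cO_X$, then $\pi(x^p)=[a]^p$, and hence $\rho(\pi(x^p)y)=x^p\rho(y)$. Thus $\rho$ is $\cO'$-linear.
\end{proof}

\begin{rmk}\label{lci}
Step 3 uses that each equation is globally defined up to a unit. Conditions (\ref{norm}) are not preserved by a general change of generators of the ideal of $X$: already in $R$ we have
\[
\gamma_p(f_1+f_2)=\sum_{0<n<p}\frac{f_1^nf_2^{p-n}}{n!\,(p-n)!}\ne0.
\]
The theorem is in fact false for local complete intersections. Every smooth projective variety is one in projective space, including the counterexamples of \cite{P1}.
\end{rmk}

\subsection{Degeneration and vanishing}\label{van}

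We deduce parts (2) and (3) of Theorem \ref{main} from (\ref{dec}). The arguments are those of Deligne--Illusie and Raynaud \cite{DI}, and of Hara \cite{Ha} for $\mathbb Q$-divisors.

If $X$ is proper, (\ref{dec}) gives $\dim H^n(X,K)=\sum_{a+b=n}\dim H^b(X,\Omega^a)$. This is (2).

For (3), let $V(A)$ denote the assertion that $H^b(X,\Omega^a(-\lceil A\rceil))=0$ whenever $a+b<d$.

\medskip\noindent\emph{Claim 1: $V(p^eA)$ holds for $e\gg0$.}
Choose $N>0$ with $NA$ integral, and write $p^e=qN+c$ with $0\le c<N$. Then $\lceil p^eA\rceil=qNA+\lceil cA\rceil$. There are finitely many values of $c$, and $q\to\infty$ with $e$. Serre duality and Serre vanishing give the claim.

\medskip\noindent\emph{Claim 2: $V(pA)$ implies $V(A)$.}
The divisor $B:=p\lceil A\rceil-\lceil pA\rceil$ is supported in $D$ and has coefficients in $[0,p-1]$. The sheaves $\Omega^a(B)$ form a complex $K(B)\supseteq K$ of $\cO'$-modules. If $B$ is locally the divisor of $\prod t_i^{b_i}$, with $0\le b_i<p$, then
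\[
K(B)=\bigoplus_{-b_i\le\nu_i\le p-1-b_i}t^\nu\Kos(\nu;\cO').
\]
Here, as in (\ref{loc}), only the summand $\nu=0$ has cohomology. So $K\to K(B)$ is a quasi-isomorphism.

Let $L:=\cO(-\lceil A\rceil)$. The terms of $K(B)\otimes_{\cO'}L'$ are the sheaves $\Omega^a(-\lceil pA\rceil)$. By $V(pA)$, its hypercohomology vanishes in degrees $n<d$. By (\ref{dec}), that hypercohomology is
\[
H^n(X,K\otimes_{\cO'}L')\cong\bigoplus_{a+b=n}H^b\big(X,(\Omega^a\otimes L)'\big).
\]
This proves $V(A)$.

\medskip
Descending induction on $e$ gives the first assertion of (3). The second is the Serre dual of the case $a=0$. The proof of Theorem \ref{main} is complete.

\subsection{Examples}

\begin{ex}
Normal toric varieties, flag varieties, Schubert varieties and ordinary abelian varieties are $F$-split \cite{BK}. Calabi--Yau varieties of finite height are quasi-$F$-split \cite{Yo}. Theorem \ref{main} applies to every smooth divisor in any of these that is Cartier, whether or not it is ample, and to every smooth complete intersection. For $r=0$ and $P$ smooth, it applies to every simple normal crossings divisor on $P$.
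\end{ex}

\begin{ex}
Let $Y$ be $F$-split, with splitting $\varphi$, and let $P$ be the total space of a line bundle $L$ on $Y$. Let $y$ be a local fibre coordinate. Send $ay^n$ to $\varphi(a)y^{n/p}$ if $p\mid n$, and to $0$ otherwise. This rule does not depend on $y$ and defines an $F$-splitting of $P$. So the theorem applies to every smooth cover of $Y$ of the form
\[
y^n+a_1y^{n-1}+\dots+a_n=0,\qquad a_i\in H^0(Y,L^i),
\]
including those of degree divisible by $p$.
\end{ex}

\begin{ex}\label{plane}
The components of $D$ must come from $P$. The surface
\[
X=\Big\{\sum x_iy_i=\sum x_i^py_i=0\Big\}\subseteq\mathbb P^2\times\mathbb P^2
\]
is a smooth complete intersection in a toric variety. It is the blow-up of $\mathbb P^2$ at all its $\mathbb F_p$-points. The exceptional curves and the strict transforms of the $\mathbb F_p$-lines form a simple normal crossings divisor $D$. The pair $(X,D)$ does not lift to $W_2(k)$ \cite{La,CT}, so its logarithmic de Rham complex is not decomposable \cite[\S4.2]{DI}.
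\end{ex}

\section{Appendix: symplectic varieties}

Here $D=0$, and we have no ambient variety. We use Deligne's criterion \cite[Th\'eor\`eme 1.5]{De}: a bounded complex $M$ is decomposable if there are an integer $n$ and a morphism $e:M\to M[2]$ in the derived category such that $e^i:\cH^{n-i}(M)\to\cH^{n+i}(M)$ is an isomorphism for all $i\ge0$.

\begin{app}
Let $X$ be smooth of dimension $2n<2p$, with a nowhere degenerate $2$-form $\sigma$. If $X$ lifts to $W_2(k)$, then $K$ is decomposable.
\end{app}

\begin{proof}
If $p=2$, then $\dim X\le p$ and \cite{DI} applies. Let $p\ge3$. By \cite[Th\'eor\`eme 2.1]{DI}, the truncation $\tau_{\le2}K$ is decomposable. So the section $\sigma'$ of $\cH^2(K)=(\Omega^2)'$ lifts to a morphism $\cO'\to K[2]$. Multiplication in $K$ turns it into a morphism $e:K\to K[2]$. Since the Cartier isomorphism is multiplicative, $e$ induces $\sigma'\wedge$ on cohomology sheaves.

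It remains to see that $\sigma^i:\Lambda^{n-i}\to\Lambda^{n+i}$ is bijective on the exterior algebra of a symplectic vector space of dimension $2n$. Split the space into $n$ planes. The exterior algebra becomes a representation of $SL_2$, with raising operator $\sigma\wedge$ and with $\Lambda^{n+i}$ of weight $i$. It is a sum of tensor powers $S^{\otimes j}$, $j\le n$, of the standard representation $S$. As $n<p$, the Clebsch--Gordan rule decomposes these into the $\operatorname{Sym}^aS$ with $a<p$. On $\operatorname{Sym}^aS$, the raising operator maps each monomial to the next with a coefficient in $[1,a]$, which is invertible. This proves the bijectivity, and Deligne's criterion applies.
\end{proof}

The statement fails in dimension $2p+2$. Let $Y$ be Petrov's liftable variety of dimension $p+1$ with non-decomposable de Rham complex \cite{P1}. Its cotangent bundle is liftable and symplectic. The projection, which is affine, and the zero section exhibit the de Rham complex of $Y$ as a retract of the direct image of that of $T^*Y$. By Lemma \ref{ret}, the de Rham complex of $T^*Y$ is not decomposable. The argument does not decide dimension $2p$.

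\end{document}
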